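\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathcal{C}}

\begin{document}

\title{Deterministic Linear-Time Algorithms for Graphs with\\
Sublinear Separators or Linearly Many Edge Crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the existence of small separators is enough for linear-time
shortest paths. For every subgraph-closed class of graphs with separators of
size $O(n^\beta)$, $\beta<1$, we give deterministic $O(n)$-time algorithms for
strongly sublinear separators, divisions into small regions, single-source
shortest paths, and Voronoi diagrams. The algorithms need no drawing,
decomposition, or degree bound, and they only add and compare edge weights.
We also treat geometric graphs whose crossings are distributed arbitrarily.
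For coordinates that fit in a constant number of machine words, we compute the
arrangement of an $n$-vertex polygon with $k$ self-crossings in deterministic
$O(n+k)$ time, for every $k$. This answers a question of Chazelle in the word
RAM model.
\end{abstract}

\section{Introduction}

A \emph{separator} of an $n$-vertex graph is a set of vertices whose removal
leaves no component with more than $2n/3$ vertices. A class of graphs has
\emph{strongly sublinear separators} if it is closed under subgraphs and its
$n$-vertex members have separators of size $O(n^\beta)$, for some $\beta<1$.
Planar graphs form such a class~\cite{LT}. So do graphs excluding a fixed
minor, graphs drawn with $O(1)$ crossings per edge, the sparse-crossing model of
road networks~\cite{EG}, intersection graphs of balls with bounded overlap in any
fixed dimension~\cite{MTTV}, and low-density graphs~\cite{HQ}.

Shortest paths in planar graphs take linear time~\cite{HKRS}. The algorithm
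uses planarity only to find a recursive decomposition by separators. For the
other classes the decomposition exists, and the obstacle is to find it in linear
time. Eppstein, Goodrich, and Strash~\cite{EGS} overcome this obstacle for
connected \emph{geometric graphs}, that is, straight-line drawings with the edges
at each vertex given in cyclic order, provided there are slightly fewer than
$n$ crossings. They first compute the \emph{planarization}, in which each
crossing becomes a vertex. Their work leads to two general questions.
\begin{itemize}
\item Does every class with strongly sublinear separators admit linear-time
algorithms for separators and shortest paths, with no geometry given?
\item Can a connected geometric graph with $n$ vertices and $k$ crossings be
planarized deterministically in $O(n+k)$ time, whatever the value of $k$?
\end{itemize}
Neither question contains the other, since a graph with few crossings may
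have a small dense subgraph. We answer the first in full, and the second for
integer coordinates.

\subsection{Previous Related Work}

Lipton and Tarjan~\cite{LT} find planar separators in linear time, and
Goodrich~\cite{Goo} does the same for recursive decompositions. For minor-closed
classes, linear-time separator algorithms are due to Reed and Wood~\cite{RW},
Wulff-Nilsen~\cite{WN}, and Bonnet \emph{et al.}~\cite{BKLLM}, and linear-time
shortest paths to Tazari and M\"uller-Hannemann~\cite{TM}. Eppstein and
Gupta~\cite{EG} obtain linear time for sparse crossing patterns when the
planarization is given. Recently, Gudmundsson, Sha, and Wong~\cite{GSW} obtained
linear-time shortest paths for certain classes of Euclidean graphs. For an
arbitrary class with strongly sublinear separators, the method of Plotkin, Rao,
and Smith~\cite{PRS} finds such separators in polynomial time (see~\cite{HQ}).
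General cut algorithms such as~\cite{CGLNPS} take almost-linear time. We know of
no previous linear bound, either for separators or for shortest paths.

Chazelle~\cite{Cha} asked whether the arrangement of a non-simple polygon can be
built in $O(n+k)$ time. Unrelated segments take $O(n\log n+k)$ time~\cite{CE}.
For polygons there are randomized algorithms with expected times
$O(n\log^* n+k)$~\cite{CCT} and $O(n+k\log^{(c)}n)$, for any fixed number $c$ of
iterations of the logarithm~\cite{EGS}. The latter paper asks to close the gap and
to remove the randomization. Chan~\cite{Chan} handles $h$ polygonal chains
deterministically in $O(n+h\log h+kn^\epsilon)$ time, and poses
$O(n+h\log h+k)$ as his main open question.

\subsection{Our Results}

Let $\C$ be any class with separators of size $O(n^\beta)$, as above. For graphs
in $\C$ we give deterministic $O(n)$-time algorithms that find
\begin{itemize}
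\item a separator of size $O(n^{1-\delta})$, where $\delta>0$ depends on $\C$,
and of size $O(n^{\beta+\epsilon})$ if the degree is bounded
(Theorem~\ref{thm:sep});
\item a division into regions of at most $r$ edges with total boundary size
$O(n/r^\delta)$, for any $r$ (Theorem~\ref{thm:div});
\item single-source shortest paths and graph Voronoi diagrams, for directed
edges with nonnegative real weights (Theorem~\ref{thm:sssp}).
\end{itemize}
We shrink the graph by a polynomial factor, using clusters that either have
little boundary or are much larger than their radius. An almost-linear algorithm
then becomes affordable. A further compression handles vertices of high degree.
These algorithms run on a RAM with $O(\log n)$-bit words, and weights are only
added and compared.

We also planarize $h$ chains in deterministic $O(n+h\log h+k)$ time on the word
RAM (Theorem~\ref{thm:plan}). This is the bound sought by Chazelle and by Chan.
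We do not obtain it for real coordinates, because one priority queue in our
algorithm uses integer keys.

\section{Separator Decompositions}

Fix the class $\C$ and its exponent $\beta$. Constants may depend on them. A
\emph{division} of a graph is a partition of its edges into \emph{regions}. If a
non-isolated vertex $v$ is incident to $\mu(v)$ regions, it contributes
$\mu(v)-1$ to the \emph{excess} of the division. The number of boundary vertices,
summed over all regions, is at most twice the excess. When a region is divided
further, the excesses add.

A vertex set has \emph{radius} at most $\rho$ if it is spanned by a tree of depth
at most $\rho$, whose root we call its \emph{center}. Two sets \emph{touch} if
they share a vertex or are joined by an edge. A family of sets has \emph{ply} at
most $a$ if no vertex lies in more than $a$ of them. Let $\nabla_\rho(G)$ be the
largest ratio of touching pairs to sets, over families of disjoint sets of radius
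at most $\rho$. We use three known results.
\begin{enumerate}
\item[(A)] (Dvo\v{r}\'ak and Norin~\cite{DN}.) There is a polynomial in $\rho$
that bounds $\nabla_\rho(G)$ for all $G\in\C$.
\item[(B)] (Plotkin, Rao, and Smith~\cite{PRS}.) For all $\ell,h\ge1$, an
$n$-vertex graph has either $h$ disjoint, pairwise touching sets of radius
$O(\ell\log n)$, or a separator of size $O(n/\ell+\ell h^2\log n)$.
\item[(C)] (Chuzhoy \emph{et al.}~\cite{CGLNPS}.) Fix $\eta>0$. Given a graph with
$m$ edges and $\epsilon\in(0,1]$, one can deterministically, in $O(m^{1+\eta})$
time, delete at most $\epsilon m$ edges so that every remaining component has
conductance at least $\epsilon/\log^{O(1)}m$.
\end{enumerate}
Here a component has conductance at least $\phi$ if the number of edges across
each of its cuts is at least $\phi$ times the smaller of the two degree sums.

We need (A) for overlapping sets. The next lemma is essentially due to Har-Peled
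and Quanrud~\cite{HQ}.

\begin{lemma}\label{lem:ply}
A family $F$ of radius at most $\rho$ and ply at most $a$ has at most
$\bigl(a+a^2(2\rho+2)^2\nabla_\rho(G)\bigr)|F|$ touching pairs.
\end{lemma}
\begin{proof}
Order $F$ randomly, and give each vertex to the first set containing it. The
\emph{core} of $A$ consists of the vertices whose whole tree path to the center of
$A$ is given to $A$. The cores are disjoint and have radius at most $\rho$.

There are at most $a|F|$ pairs in which one set contains the center of the other.
For any other touching pair $A,B$, there is a tree path from the center of $B$
that avoids $A$ and ends next to a vertex $v\in A$. This path and the tree path of
$A$ to $v$ meet at most $a(2\rho+2)$ sets. With probability at least
$(a(2\rho+2))^{-2}$, the first of these sets is $A$ and the second is $B$. In that
case the two cores touch. At most $\nabla_\rho(G)|F|$ pairs of cores touch, so the
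bound follows by taking expectations.
\end{proof}

Call a graph \emph{$\lambda$-sparse} if, for all integers $\rho,a\ge1$, every
family $F$ of radius at most $\rho$ and ply at most $a$ has at most
$(\lambda\rho a)^c|F|$ touching pairs. By (A) and Lemma~\ref{lem:ply}, we can fix
the constant $c$ so that all graphs in $\C$ are $O(1)$-sparse. A $\lambda$-sparse
graph with $n$ vertices has the following properties.
\begin{enumerate}
\item[(i)] It has at most $\lambda^cn$ edges, and its subgraphs are
$\lambda$-sparse.
\item[(ii)] The touching graph of a family of radius $\rho$ and ply $a$ is
$4\lambda\rho a$-sparse. Indeed, taking unions turns a family of radius $\rho'$
and ply $a'$ in the touching graph into one of radius
$\rho'(2\rho+1)+\rho\le4\rho\rho'$ and ply $aa'$.
\item[(iii)] It has a separator of size $O(\lambda^{2c}n^{\beta_0})$, where
$\beta_0=1-1/(4c+4)$. This is (B) with $\ell=n^{1-\beta_0}$ and a sufficiently
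large $h=O((\lambda\ell\log n)^c)$.
\end{enumerate}

\section{Separators from Clusters}

Suppose we are given a $\lambda$-sparse graph with $n$ vertices, $m$ edges, and
maximum degree at most $\Delta$, together with a parameter $q\ge1$. We partition
its vertices into \emph{clusters} by ball growing~\cite{Awe}, with a size limit
$s$ chosen below.
\begin{enumerate}
\item Grow a breadth-first ball in the remaining graph, one layer at a time. If it
reaches $s$ vertices, stop at once and call it \emph{full}. Otherwise, stop when
at most $(1+e)/q$ remaining edges leave it, where $e$ is the number of edges
inside it. Remove the ball, and repeat until no vertices remain.
\item Merge each non-full ball that is adjacent to a full ball into one such full
ball.
\end{enumerate}
This takes $O(n+m)$ time. Each complete new layer multiplies $1+e$ by at least
$1+1/q$. Hence the balls, and also the merged clusters, have radius at most some
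$\rho=O(q\log n)$. Put $s=\lceil q(\lambda\rho)^c\rceil$. A cluster has at most
$s+s^2\Delta$ vertices.

At most $n/s$ clusters contain a full ball. By sparseness, they form at most $n/q$
adjacent pairs. Any other cluster is adjacent to no full ball, so each edge
leaving it joins two non-full balls. Such an edge was a remaining edge when the
earlier of these two balls was removed. There are thus at most $(n+m)/q$ of them.
We have shown the following.

\begin{lemma}\label{lem:cluster}
In $O(n+m)$ time, we can partition the vertices into clusters of radius
$O(q\log n)$ and size $\Delta(\lambda q\log n)^{O(1)}$, with $O((n+m)/q)$ adjacent
pairs of clusters.
\end{lemma}

The graph of clusters is small enough for (C).

\begin{lemma}\label{lem:sep}
Fix $\gamma>0$ and $\beta'<1$. Let $G$ be a $\lambda$-sparse graph whose
$x$-vertex subgraphs have separators of size $O(\lambda^{2c}x^{\beta'})$, and let
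$X$ be its set of vertices of degree greater than $\Delta$. In $O(n+m)$ time we
can find a separator of size
\[
|X|+O\bigl((\lambda\Delta n^\gamma)^{C}n^{\beta'}\bigr),
\]
where $C$ depends only on $c$. The time bound is independent of $\lambda$ and
$\Delta$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:cluster} to $G-X$ with $q=n^\gamma$, and let $\sigma$ be the
bound on cluster size. The graph $H$ of adjacent clusters has degree at most
$\sigma\Delta$. It has $O((n+m)/n^\gamma)$ edges, and at most $n^2$, so (C) with
$\eta=\gamma/2$ runs on it in $O(n+m)$ time. For a large constant $A$, put
\[
\phi=A\lambda^{2c}\sigma^3\Delta n^{\beta'-1},\qquad \epsilon=\phi\log^An .
\]
If $\epsilon\ge1$, the set of all vertices meets the claimed bound. Otherwise, use
(C) to delete at most $\epsilon m$ edges of $H$, leaving components of conductance
at least $\phi$. Output $X$ together with one end cluster of each deleted edge.
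This set has at most $|X|+\sigma\epsilon\lambda^cn$ vertices, as required.

It remains to show that no component $U$ represents more than $n/2$ vertices of
$G$. If one does, it has $y\ge n/2\sigma$ clusters. Repeated splitting with
$O(\sigma)$ separators breaks $G$ into components of at most $y/4$ vertices. These
separators meet $z=O(\sigma\lambda^{2c}n^{\beta'})$ clusters, and $z\le y/4$ since
$\phi<1$. Clusters are connected, so the other clusters of $U$ fall into mutually
nonadjacent groups of at most $y/4$ each. Some union of groups has between $y/4$
and $y/2$ clusters, and at most $z\sigma\Delta$ edges of $U$ leave it. The
conductance of $U$ is then at most $4z\sigma\Delta/y<\phi$, a contradiction.
\end{proof}

By (iii), we may always take $\beta'=\beta_0$. With $\gamma=(1-\beta_0)/6C$ and
$\Delta=n^\gamma$, we have $|X|\le2\lambda^cn^{1-\gamma}$. Hence there are
constants $\delta_0>0$ and $K_0$ such that we find a separator of size
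$O(n^{1-\delta_0})$ in any $\lambda$-sparse graph with $n\ge\lambda^{K_0}$. For
bounded-degree graphs in $\C$ we instead take $\beta'=\beta$, $\Delta=O(1)$, and
$\gamma$ as small as we like.

\begin{theorem}\label{thm:sep}
A separator of size $O(n^{1-\delta_0})$ in an $n$-vertex graph of $\C$ can be found
deterministically in $O(n)$ time. For bounded degree, the size can be made
$O(n^{\beta+\epsilon})$, for any fixed $\epsilon>0$.
\end{theorem}

Now apply the separator algorithm recursively. Each step splits the edges in two
and copies the separator vertices to both sides, until at most $r$ vertices
remain. The recursion has depth $O(\log n)$, and the standard recurrence of
Frederickson~\cite{Fre} bounds the number of copies.

\begin{corollary}\label{cor:slow}
If $r$ exceeds $\lambda^{K_0}$ and a suitable constant, then a $\lambda$-sparse
graph can be divided into regions of at most $r$ vertices, with excess
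$O(n/r^{\delta_0})$, in $O((n+m)\log n)$ time.
\end{corollary}

\section{Divisions}

To remove the logarithmic factor, we run Corollary~\ref{cor:slow} on a smaller
graph. Vertices of high degree can no longer be set aside, since each could end up
in as many regions as it has edges. We therefore compress their adjacencies too.

Let $G\in\C$ be $\lambda$-sparse with $\lambda=O(1)$, and let $q\ge\log n$. Let
$\rho=O(q\log n)$ be the radius bound of Lemma~\ref{lem:cluster}, which does not
depend on the degree. Put
\[
a=2(\lambda\rho)^c,\qquad D=1+4\bigl(\lambda(2\rho+1)a\bigr)^c,\qquad \Delta=qD .
\]
Let $X$ be the set of $O(n/\Delta)$ vertices of degree greater than $\Delta$, and
apply Lemma~\ref{lem:cluster} to $G-X$. The clusters have size at most
$\sigma=q^{O(1)}$.

Call a cluster \emph{rich} if it has more than $a$ neighbors in $X$, and
\emph{poor} otherwise. Suppose there are $I$ adjacent pairs consisting of a rich
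cluster and a vertex of $X$. There are at most $I/a$ rich clusters, so sparseness
gives $I\le(a/2)(I/a+|X|)$. Thus $I\le a|X|$.

\begin{lemma}\label{lem:hub}
In $O(n)$ time, we can partition the poor clusters that have neighbors in $X$ into
at most $2|X|$ groups, called \emph{hubs}, so that the following hold. The clusters
of a hub have at most $D$ neighbors in $X$ altogether. One of these neighbors, the
\emph{owner}, is adjacent to all of them. Each vertex owns $O(\log n)$ hubs.
\end{lemma}
\begin{proof}
Call $x\in X$ \emph{live} if it is adjacent to an unassigned poor cluster. In one
round, each live $x$ in turn opens a hub. It adds its unassigned poor clusters one
by one, until none remains or the next would raise the number of neighbors above
$D$.

At the start of a round, associate with each live $x$ the union of $\{x\}$ and its
unassigned poor clusters. This family has radius at most $2\rho+1$ and ply at most
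$a$. So at least half of its sets touch at most $D-1$ others. For each such $x$,
all its clusters fit in one hub, and $x$ is not live after the round. The number
of live vertices therefore halves in each round, which gives both bounds on the
number of hubs.

We scan the neighbor list of a cluster once when it is assigned, and we discard
assigned clusters from the list of $x$ as we meet them. Each hub costs $O(D)$
further time, which includes its one failed attempt. The total is
$O(n+D|X|)=O(n)$.
\end{proof}

First consider the poor clusters that are adjacent to no other cluster. Those with
no neighbor in $X$ are components of $G$, and each becomes a region. We pack the
others, with their incident edges, into regions hub by hub. Each such region has at
most $qD+\sigma\Delta$ edges, and all but one per hub have at least $qD$. Each adds
at most $D$ to the excess, for a total of $O(n/q+D|X|)=O(n/q)$.

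For the rest of $G$, form a graph $H$ whose nodes are the remaining clusters, the
hubs, and the vertices of $X$. Its edges join
\begin{itemize}
\item adjacent clusters, and adjacent vertices of $X$;
\item each poor cluster to its hub, if it has one;
\item each rich cluster, and each hub, to its neighbors in $X$.
\end{itemize}
Then $H$ has size $O(n/q+D|X|)=O(n/q)$. Represent each hub by the union of its owner
and its clusters. This makes $H$ a subgraph of the touching graph of a family of
radius $2\rho+1$ and ply $O(\log n)$. By (ii), $H$ is $q^{O(1)}$-sparse. We divide
it by Corollary~\ref{cor:slow}, with $r$ a sufficiently large constant power of
$q$. This takes $O((n/q)\log n)=O(n)$ time.

For a node $u$ of $H$, let $V(u)$ be its own vertex set if $u$ is a cluster or a
vertex of $X$, and its set of neighbors in $X$ if $u$ is a hub. Every remaining
edge of $G$ has both ends in $V(u)\cup V(v)$ for some edge $uv$ of $H$. We put it
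in the region of $uv$. The resulting regions have at most $r\max(\sigma,D)$
vertices.

A vertex of a cluster lies only in regions that contain the cluster. A vertex
$x\in X$ lies only in regions that contain the node $x$ or a hub adjacent to it,
and each such hub shares a region with the node $x$. So the excess in $G$ is at
most $\max(\sigma,D)$ times the excess in $H$. This is $O(n/q)$ by the choice of
$r$.

\begin{lemma}\label{lem:fast}
There is a constant $K$ such that, for any $q\ge\log n$, an $n$-vertex graph of $\C$
can be divided in $O(n)$ time into regions of at most $q^K$ edges, with excess
$O(n/q)$.
\end{lemma}

For regions of a prescribed size $r$, apply the lemma to $G$ and then to each
resulting region. Each time, let $q$ be the larger of $r^{1/K}$ and the logarithm of
the current size bound. If the regions are still too large, they have
$(\log\log n)^{O(1)}$ edges. After local renumbering, each is then described by
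$o(\log n)$ bits. We run Corollary~\ref{cor:slow} once for each distinct
description, in $o(n)$ total time, and copy the answers.

\begin{theorem}\label{thm:div}
There is a $\delta>0$ such that, for every $r\ge1$, an $n$-vertex graph of $\C$ can
be divided deterministically in $O(n)$ time into regions of at most $r$ edges, with
excess $O(n/r^\delta)$.
\end{theorem}

\section{Planarization}

In this section the input consists of $h$ polygonal chains with $n$ edges and $k$
crossings. We want their trapezoidal decomposition inside a bounding box.
Coordinates are $O(w)$-bit integers, where $w\ge\log n$ is the word size. We call
time $O(n+k+h\log n)$ \emph{linear}; it equals $O(n+k+h\log h)$.

As usual, we assume general position. Auxiliary segments passed to a subproblem are
perturbed by $2^{-O(w)}$ to restore it. Our recursion has constant depth, so all
coordinates keep $O(w)$ bits. It suffices to find the crossings in order along each
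edge, because Chan~\cite{Chan} decomposes a plane graph of size $N$ with $h$
components in $O(N+h\log h)$ time.

\subsection{Very Small Instances}

We begin with a plane sweep~\cite{BO} whose searches use Fredman's
technique~\cite{Fred}. Chan and Zheng~\cite{CZ} apply that technique to tiny
geometric subproblems in a similar way.

\begin{lemma}\label{lem:tiny}
After $o(n)$ preprocessing, any instance with $b\le(\log\log n)^{O(1)}$ edges, $h'$
chains, and $k'$ crossings can be solved in $O(b+k'+h'\log b)$ time.
\end{lemma}
\begin{proof}
The trapezoidal decomposition is a connected planar map with $O(b+k')$ edges, so it
has an encoding of $O(b+k')$ bits~\cite{Tut}. Add $O(1)$ bits per vertex and edge
for its type and direction, and $O(\log b)$ bits for the start of each chain. By
tracing the chains, we can read from this code which input edge lies directly above
each input vertex. Take as \emph{candidates} all strings of $O(b^2)$ bits that decode
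to such an assignment, and give a string of length $\ell$ the weight $4^{-\ell}$.
The total weight is $O(1)$, and the true code has weight $2^{-O(b+k'+h'\log b)}$.

Sweep from left to right, keeping the edges on the sweep line in a linked list.
Event coordinates are rationals of $O(w)$ bits, so scaling and rounding turns them
into $O(w)$-bit integers in the same order. The event queue has $w^{O(1)}$ keys, and
so takes constant time per operation~\cite{PT}. Every event now takes constant time,
except for locating a vertex $u$ that has no edge to its left.

To locate $u$, discard the candidates that do not place it in a gap of the current
list. Take the weighted median of the gaps named by the others, and compare $u$ with
the two edges bounding it. Either $u$ lies in this gap, or we discard at least half
of the remaining weight and repeat. The true code is never discarded, so the whole
sweep makes $O(b+k'+h'\log b)$ such tests.

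The gap to be tested depends only on the chain lengths and on the sequence of
earlier events and test outcomes. We precompute it for all such sequences, in a
trie, in time $2^{b^{O(1)}}=o(n)$.
\end{proof}

We next reduce an instance of size $n$ to instances of size $L^{O(1)}$, where
$L=\lceil\log n\rceil$. So suppose that we have a linear-time \emph{solver} for
those. We may assume $k\le nL$, by running the $O(n\log n+k)$-time algorithm
of~\cite{CE} in parallel. That algorithm also decomposes any $O(n/L)$ of our edges in
$O(n+k)$ time. Cut the chains into $O(h+n/L)$ \emph{pieces} of at most $L$ edges,
and choose a \emph{base} vertex in each. We can afford one point location~\cite{Kir}
per piece.

We use planar separators as follows~\cite{Fre,Goo}. Given a subdivision into $M$
trapezoids and a number $r$, we can in $O(M)$ time \emph{select} $O(M/\sqrt r)$
closed cells so that each component of the rest, called a \emph{zone}, consists of
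at most $r$ cells. A vertical segment that avoids the tops and bottoms of the
selected cells lies in one selected cell or in one zone. In a trapezoidal
decomposition, it therefore meets $O(r)$ edges. This observation is Chan's~\cite{Chan}.

\subsection{Blocking Vertical Segments}

A \emph{wall} for a set $R$ of edges is a vertical segment that avoids $R$. We seek
a small $R$ whose walls meet few pieces. Like Bar-Yehuda and Chazelle~\cite{BC} and
Chan, we start from an interval tree. Their chains are disjoint and can be joined
along its lines by Jordan sorting. Ours may cross, so we use a counting argument.

\begin{lemma}\label{lem:net}
For any constant $a$, we can find in linear time a set $R$ of $O(n/L)$ edges with
the following property. There is a set of $O(n/L^a)$ \emph{ignored} pieces, which we
do not compute, such that every wall for $R$ meets $O(L^6)$ other pieces.
\end{lemma}
\begin{proof}
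Let $g=L^{2a+5}$ and $\kappa=L^{a+1}$. Take a generic vertical line with at most half
of the pieces entirely on each side. Store with it the pieces it meets, and recurse
on both sides until at most $g$ pieces remain. Each leaf of this recursion is a
\emph{block}. For each piece stored at a line, choose one of its points on that line
as its \emph{root}. Sort the roots along the line, and cut the list into blocks of
$g$ pieces, the last possibly smaller. The \emph{stem} of such a block is the
interval spanned by its roots. There are $B=O(n/g)$ blocks and $O(L)$ levels.

Decompose each block with the solver, and select cells with $r=L^4$. Let $R$ consist
of the edges supporting their tops and bottoms. Then $|R|=O((n+k)/L^2)=O(n/L)$, and
a wall for $R$ meets $O(L^4)$ pieces of any one block.

First ignore the $O(n/L^a)$ pieces that meet more than $\kappa$ others. Then, while
some wall meets more than $AL^6$ pieces not yet ignored, add it to a set $W$ and
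ignore those pieces. Here $A$ is a large constant. If this second step ignores $J$
pieces, then $J\ge AL^6|W|$. By merging and shifting walls, we may assume that those
in $W$ are disjoint and avoid the stems. Leaf blocks lie in disjoint vertical slabs,
so they account for $O(L^4|W|)$ of the $J$ pieces.

Now fix one level of the tree, with $B'$ blocks. Follow each of its pieces counted in
$J$ from its root to a first point on $W$. This assigns to the piece a pair (block,
wall), and each pair arises $O(L^4)$ times. Keep one path for each of the $p$
distinct pairs, and shorten it to begin at its last point on its own stem. A piece
meets only one line of its level. So each path meets at most $L$ other stems, at
most $\kappa$ other paths, and no other wall of $W$.

We bound $p$ by sampling, in the manner of Clarkson and Shor~\cite{CS}. Keep each
stem with probability $1/(L+1)$ and each wall with probability $1/(\kappa+1)$. A path
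\emph{survives} if its stem and wall are kept, it meets no other kept stem, and it
meets no path leading to another kept wall. This has probability
$\Omega(1/L\kappa)$. Contract each kept stem to a point, and likewise each kept wall
together with its surviving paths, apart from their initial ends. The surviving
pairs are then the edges of a simple planar graph. Taking expectations,
\[
\frac{p}{L\kappa}=O\left(\frac{B'}{L}+\frac{|W|}{\kappa}\right),
\qquad\text{so}\qquad p=O(\kappa B'+L|W|).
\]
Summing over levels gives $J=O(L^4\kappa B+L^6|W|)$. For large $A$ the second term is
at most $J/2$. Hence $J=O(L^4\kappa B)=O(n/L^a)$.
\end{proof}

\subsection{Confining the Pieces}

Walls give no direct control over crossings with the tops and bottoms of cells. We
obtain that control by putting many layers of edges above and below every cell. Call
a piece \emph{loose} if it meets a selected cell.

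\begin{lemma}\label{lem:zones}
For each constant $b$ there is a constant $a$ with the following property. Suppose
$|R|=O(n/L)$, and every wall for $R$ meets $O(L^b)$ pieces apart from $O(n/L^a)$
ignored ones. Then in linear time we can build a subdivision, select cells, and list
the loose pieces, so that
\begin{enumerate}
\item tops and bottoms of cells lie on input edges or on the bounding box;
\item each zone contains $L^{O(1)}$ base vertices, and $O(n/L^2)$ pieces are loose;
\item the vertical sides of selected cells have $O(n)$ intersections with pieces that
are not ignored.
\end{enumerate}
\end{lemma}
\begin{proof}
Decompose $R$ and select cells with $r=L^{12}$. Their tops and bottoms, cut at all
their endpoints, form a set $S$ of $O(n/L^5)$ noncrossing segments. A vertical segment
meeting $j$ members of $S$ meets $O((j+1)L^{12})$ edges of $R$, and hence
$O((j+1)L^{b+12})$ pieces that are not ignored.

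Mark the endpoints of $S$. In each trapezoid of the decomposition of $S$, also mark
every $L^5$-th base vertex in left-to-right order. Let $t=2L^3$. From each marked
point, draw a vertical segment through the next $t+1$ members of $S$ in each
direction, or to the box. Together with $S$, these segments form our subdivision. It
has $O(n/L^2)$ trapezoids, and a sweep builds it in $O(n)$ time. Select cells in it
with $r=L^{2b+30}$. There are $O(n/L^{b+17})$ selected cells.

The \emph{column} of a cell $\tau$ lies over the same $x$-interval as $\tau$, and
extends to the $t$-th member of $S$ above and below, or to the box. No marked point of
the column lies strictly inside this interval, for its vertical segment would cut
$\tau$. So the members of $S$ in the column span it from side to side, and each layer
between them contains $O(L^5)$ base vertices. In particular, a zone contains $O(rL^5)$
base vertices.

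Consider a piece that meets $\tau$ and is not ignored. There are three possibilities.
\begin{itemize}
\item Its base lies in the column. This holds for $O(L^8)$ pieces.
\item It meets a vertical side of the column. This holds for $O(L^{b+15})$ pieces.
\item It meets all $t$ spanning segments on one side of $\tau$. These lie on distinct
edges, at most $L$ of which are its own, so it has at least $L^3$ crossings. The
entire input has only $O(n/L^2)$ such pieces.
\end{itemize}
Summing over the selected cells proves claim~2. Since a piece has at most $L$ edges,
the second case also proves claim~3.

Finally, locate the base vertices. A piece whose base is in a selected cell is loose.
For each zone, run the solver on the $O(r)$ segments of its boundary and the pieces
based in it. This reveals the other loose pieces. Crossings with nonvertical sides
are crossings of the input. Vertical sides contribute $O(n)$ crossings by claim~3, plus
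$O(rL\cdot n/L^a)$ from ignored pieces. For $a=2b+31$ the total time is linear.
\end{proof}

We now finish in three rounds.
\begin{enumerate}
\item Apply Lemma~\ref{lem:net} and then Lemma~\ref{lem:zones}, with $b=6$. Let $R'$
be the set of $O(n/L)$ edges of loose pieces. It includes the edges supporting the
selected cells. So a wall for $R'$ meets only pieces based in a single zone, of which
there are $L^{O(1)}$.

\item Apply Lemma~\ref{lem:zones} to $R'$, now with no ignored pieces. Take the new
loose edges and the vertical sides of the new selected cells. These $O(n/L)$ segments
have $O(n+k)$ intersections by claim~3, so we can decompose them in $O(n+k)$ time. Each
resulting trapezoid lies in one zone or selected cell and is crossed by no loose
edge. It therefore meets only $L^{O(1)}$ input edges.

\item Select cells in this last decomposition, with $r=L^{O(1)}$ so large that there
are $O(n/L^2)$ incidences between input edges and selected cells. Find the loose
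pieces as in Lemma~\ref{lem:zones}, and cut them at the boundaries of the selected
cells using~\cite{CE}. Each zone or selected cell now holds an instance of size
$L^{O(1)}$. These instances have $O(n)$ edges and $O(h+n/L)$ chains in all, and every
crossing not on a boundary occurs in exactly one. Solve them, and concatenate the
lists of crossings along each edge.
\end{enumerate}

All three rounds take linear time. Two applications of this reduction lead to
instances of size $(\log\log n)^{O(1)}$, to which Lemma~\ref{lem:tiny} applies.

\begin{theorem}\label{thm:plan}
On a word RAM, the trapezoidal decomposition of $h$ polygonal chains with $n$ edges,
$k$ crossings, and $O(w)$-bit integer coordinates can be computed deterministically in
$O(n+k+h\log h)$ time.
\end{theorem}

A connected geometric graph has $O(n+k)$ edges. Detach one end of each edge outside a
spanning tree, and trace closely around the resulting tree. This gives one chain, with
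four crossings for each crossing of the graph.

\begin{corollary}\label{cor:plan}
A connected geometric graph with $n$ vertices, $k$ crossings, and $O(w)$-bit integer
coordinates can be planarized deterministically in $O(n+k)$ time.
\end{corollary}

\section{Applications}

\subsection{Recursive Divisions}

Consider a directed graph of bounded degree with at most $N$ vertices. A
\emph{hierarchy} for it is a sequence of nested vertex partitions $P_0,\dots,P_\ell$,
from singletons to a single part, stored as a tree of size $O(N)$. We require that the
parts of $P_i$ have at most $r_i$ vertices, where $r_0=1$, $2\le r_1=O(1)$, and
$r_\ell=N$. We also require, for $i<\ell$, that
\[
r_i^2\le r_{i+1},\qquad r_i=(\log r_{i+1})^{O(1)},\qquad
e_i=O(N/\log^5r_{i+1}),
\]
where $e_i$ counts the edges between different parts of $P_i$.

Let $G$ be a weighted directed graph whose underlying graph is connected and lies in
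$\C$. Divide it recursively by Lemma~\ref{lem:fast}, using $q=\log^5r_{i+1}$ inside
regions with size bound $r_{i+1}$, until the size bound is constant. The total excess
at level $i$ is $O(n/\log^5r_{i+1})$. Since $G$ is connected, the number of regions at
a level is at most the excess plus one. So the tree of regions has size $O(n)$. The
first two levels take $O(n)$ time. We obtain all the others at once by tabulation, as
for Theorem~\ref{thm:div}.

List the edges so that every region is consecutive. Replace each vertex by a directed
cycle of weight zero, with one copy for each incident edge, in list order. Distances
are unchanged and the degree is bounded. Each region defines a part, consisting of the
copies at the ends of its edges. Only cycle edges run between parts, and their number
is at most twice the excess.

\begin{lemma}\label{lem:hier}
In $O(n)$ time we can transform $G$ into a bounded-degree graph with the same
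distances, together with a hierarchy having $N=O(n)$.
\end{lemma}

\subsection{Single-Source Shortest Paths and Voronoi Diagrams}

The next algorithm, and the charging argument behind it, are those of Henzinger
\emph{et al.}~\cite{HKRS}. We include a proof because our divisions bound only the total
boundary size at each level.

Each vertex has a distance label, which is initially $0$ at the source and $\infty$
elsewhere. It is \emph{active} if it has not been scanned since receiving its current
finite label. The \emph{key} of a part is its least active label, or $\infty$. Each part
keeps its children in a binary heap by key. Let $b_0=1$, and for $0<i<\ell$ let $b_i$ be
$\log^2r_{i+1}$ rounded up to a power of two.

A call on a singleton scans the vertex, relaxing its outgoing edges. A call on a part of
$P_i$, $i>0$, repeatedly calls the child of least key. It returns when its own key is
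$\infty$ or, if $i<\ell$, after $b_i/b_{i-1}$ such calls. We make one call on the root.
This is a label-correcting algorithm, so it terminates with the correct distances.

The heap entry of a running part is refreshed when its call returns. Thus a call at
level $i$ costs its parent $O(\log r_{i+1})$ time. An edge has \emph{level} $j$ if its
ends first share a part in $P_{j+1}$. Relaxing it requires heap updates only up to that
part, at cost $O(\log r_{j+1})=O(b_j)$.

\begin{lemma}\label{lem:hkrs}
Given a hierarchy, this algorithm takes $O(N)$ time.
\end{lemma}
\begin{proof}
By induction, every label assigned during a call is at least the key at the start of the
call. Hence the start keys of its child calls are nondecreasing, and lie between its own
start and end keys.

A call is \emph{stable} if no later call on the same part has a smaller start key. A
stable call is \emph{upset} if some later call on the same part starts below its end key.
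The children of a stable call that is not upset are stable. So every call is either
stable or a descendant of an upset call.

We claim that the number of upset calls on a part $Q$ is at most the number of vertices
of $Q$ with an edge entering from outside. Given an upset call, let $x$ be the least start
key of a later call on $Q$. The first later call with start key $x$ is the next stable
one, and the call on $Q$ just before it ended with key greater than $x$. Between these two
calls, an entering edge gave the label $x$ to some $v\in Q$. That label never drops again,
since otherwise a later call on $Q$ would start below $x$. So distinct upset calls yield
distinct vertices $v$, proving the claim.

Let $s_i$ be the number of stable calls at level $i$. Only the last scan of a vertex is
stable, so $s_0\le N$. For $0<i<\ell$, a stable call is upset, or is the last call on its
part, or has $b_i/b_{i-1}$ stable children. At most $e_i+1$ parts of $P_i$ are ever called.
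Therefore
\[
b_is_i\le b_{i-1}s_{i-1}+b_i(2e_i+1),
\]
and so $s_i=O(N/b_i)$. Apart from relaxations, the stable calls cost
$\sum_iO(N/\log r_{i+1})=O(N)$.

An upset call at level $i$ has $O(b_i)$ descendants. These cost $O(b_i^2)$ in all, including
their relaxations of edges of level at most $i$. Any other relaxation of an edge of level
$j$ occurs in a stable scan, or below an upset call of level less than $j$. For a fixed edge,
the claim bounds the number of these by
\[
1+\sum_{i<j}r_ib_i=(\log r_j)^{O(1)}=O(b_j).
\]
The remaining cost is thus $\sum_iO(e_ib_i^2)=\sum_iO(N/\log r_{i+1})=O(N)$.
\end{proof}

The \emph{Voronoi diagram} of a set of sites labels each vertex with its nearest site. To
compute it, add a source joined to all sites by edges of weight zero, and read the labels
from the shortest path tree. The new vertex enlarges separators by at most one, so we remain
in a class with strongly sublinear separators. Lemmas~\ref{lem:hier} and~\ref{lem:hkrs},
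applied to the component of the source, give our main result.

\begin{theorem}\label{thm:sssp}
Let $\C$ be any class with strongly sublinear separators. Given only the adjacency lists of
an $n$-vertex directed graph with nonnegative real weights whose underlying graph is in $\C$,
we can compute single-source shortest paths, or the Voronoi diagram of any set of sites,
deterministically in $O(n)$ time.
\end{theorem}

For a connected geometric graph with arbitrary crossings, compute the planarization by
Corollary~\ref{cor:plan}, add the extra source if needed, and divide the result recursively.
Put each original edge in the region of its first fragment. An edge whose fragments lie in
different regions passes through a boundary crossing vertex, and moving it adds at most one to
the excess. So the excess grows by at most a constant factor, and we get a hierarchy with
$N=O(n+k)$.

\begin{corollary}
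In a connected geometric graph with $n$ vertices, $k$ crossings, $O(w)$-bit integer coordinates,
and nonnegative real weights, single-source shortest paths and Voronoi diagrams can be computed
deterministically in $O(n+k)$ time.
\end{corollary}

\section{Conclusions and Future Work}

Whenever strongly sublinear separators exist throughout a subgraph-closed class, they can be
found in linear time, and so can shortest paths. For drawings with integer coordinates,
planarization takes time linear in the size of its output. Several questions remain.
\begin{itemize}
\item Does Theorem~\ref{thm:plan} hold deterministically for real coordinates? The only
essential use of integers is the event queue in Lemma~\ref{lem:tiny}.
\item Can separators of size $O(n^\beta)$ be found in linear time in every class that has them?
We lose a factor $n^\epsilon$ for bounded degree, and more in general.
\item Can shortest paths be found deterministically in linear time in graphs of crossing number
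$O(n)$ when no drawing is given?
\end{itemize}

\end{document}
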